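\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[nameinlink,noabbrev,capitalize]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\HS}{\mathsf{HS}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sW}{\mathsf{W}}

\title{Sharp Mixing Times for Every Systematic Scan of the Transposition Shuffle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
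A basic way to sample a permutation of $n$ cards is to repeatedly select a position and exchange the card there with a uniformly random card. When the positions are selected at random, mixing takes $\frac12 n\log n$ steps. We determine the mixing time of every \emph{systematic scan}, in which the positions are selected in sweeps and each sweep may use an arbitrary order. We show that the total variation distance of the whole deck from uniform is an explicit function of the motion of a single card, up to an error that vanishes as the number of sweeps grows. This locates the mixing time of every scan to within $O(n)$ steps. In particular, the cyclic-to-random shuffle has cutoff at $(0.1618\ldots)\,n\log n$, which proves a conjecture of Mossel, Peres, and Sinclair [FOCS '04]. Sweeping back and forth is the slowest possible scan and has cutoff at $(0.1978\ldots)\,n\log n$. On the other hand, alternating between two explicit orders mixes the deck in $O(n)$ steps. This gives a negative answer to their question of whether every semi-random transposition shuffle needs $\Omega(n\log n)$ steps.
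\end{abstract}

\section{Introduction}
Many Markov chains for high-dimensional distributions are built from local updates, one for each of $n$ sites. To run such a chain, one must decide which site to update next. The \emph{random scan} picks it uniformly at each step, while a \emph{systematic scan} sweeps through all the sites in a prescribed order. A long-standing expectation is that in natural models, a systematic scan is never much slower than the random scan and is faster by at most a factor of order $\log n$~\cite{diaconis,LP}. For general Gibbs samplers this is false~\cite{RR,He}, and Gaitonde and Mossel~\cite{GM} showed that the worst-case loss in spectral gap per update is of order exactly $n^2$. They asked whether the structure of specific systems allows tighter comparisons.

One of the oldest test cases is card shuffling. Fix a sequence of positions $\ell_1,\ell_2,\ldots\in[n]$. At time $t$, exchange the cards in positions $\ell_t$ and $R_t$, where the $R_t$ are independent and uniform on $[n]$. This process is called a \emph{semi-random transposition shuffle}. Its random scan version is the random transposition shuffle, which mixes in $\frac12n\log n$ steps by the theorem of Diaconis and Shahshahani~\cite{DS}. The choice $\ell_t\equiv t \pmod n$ gives the \emph{cyclic-to-random shuffle}. Aldous and Diaconis~\cite{AD} asked for its mixing time in 1986, and Mironov~\cite{mironov} later used it as a model for the RC4 cipher.

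Mossel, Peres, and Sinclair~\cite{MPS} proved that the cyclic-to-random shuffle mixes in $\Theta(n\log n)$ steps. They conjectured that it has \emph{cutoff}, meaning that the distance to uniform falls from near $1$ to near $0$ in a window of negligible length. They also asked whether every semi-random transposition shuffle requires $\Omega(n\log n)$ steps. We settle both problems by computing the distance to uniform for all systematic scans at once:
\begin{enumerate}
\item For any sequence of sweep orders, we give an asymptotically exact formula for the total variation distance of the deck in terms of a single card. The mixing time is thereby determined to within $O(n)$ steps by a product of $n\times n$ projection matrices.
\item We use the formula to find the cutoff time of the cyclic-to-random shuffle, and to identify the slowest and fastest scans. Every systematic scan is asymptotically at least $2.5$ times faster than the random scan, and some are faster by a factor of order $\log n$.
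\end{enumerate}

\subsection{Background and Our Results}
Throughout, $n\geq3$. A \emph{scan} is a deterministic sequence $(\ell_t)_{t\geq1}$ in which every \emph{sweep} $(\ell_{in+1},\ldots,\ell_{in+n})$, $i\geq0$, is an ordering of $[n]$. Different sweeps may use different orders. Let $\sigma_t(x)$ be the position at time $t$ of the card that started at $x$, so that $\sigma_0$ is the identity and $\sigma_t=(\ell_t\ R_t)\sigma_{t-1}$. We write $d(t)$ for the total variation distance between the law of $\sigma_t$ and the uniform distribution $\pi$ on $S_n$, and set $\tmix(\varepsilon)=\min\{t:d(t)\leq\varepsilon\}$.

The random scan is slow because of cards that have never been touched. A scan touches every card in its first sweep, so this obstruction disappears. What remains is a small bias in the position of each card. We measure it by
\begin{equation*}
v(t):=n\sum_{x,y\in[n]}\left(\Pr(\sigma_t(x)=y)-\frac1n\right)^2,
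\end{equation*}
the sum of the chi-square distances of the individual cards from uniform. Our main result is that this quantity determines the distance of the whole deck. Let $\Phi$ be the standard normal distribution function.

\begin{theorem}
\label{thm:main}
There is a function $\delta$, with $\delta(s)\to0$ as $s\to\infty$, such that for every $n$, every scan, and every $t$,
\begin{equation}
\label{eq:profile}
\left|d(t)-\left(2\Phi\left(\tfrac12\sqrt{v(t)}\right)-1\right)\right|\leq\delta(t/n).
\end{equation}
Moreover, there is an absolute constant $C$ such that
\begin{equation}
\label{eq:quant}
d(t)\leq C\left(\sqrt{v(t)}+e^{-t/(10n)}\right).
\end{equation}
\end{theorem}

The Gaussian expression in \eqref{eq:profile} is what the central limit theorem would give if the $n$ cards moved independently. The error is uniform in $n$, so the theorem is informative after a large constant number of sweeps. Since $v(t)$ shrinks by a constant factor in every sweep, we obtain the following dichotomy.

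\begin{corollary}
\label{cor:window}
Let $t_*=\min\{t:v(t)\leq1\}$. For every $0<\varepsilon<1$ there is a constant $C_\varepsilon$ such that every scan satisfies
\begin{equation*}
|\tmix(\varepsilon)-t_*|\leq C_\varepsilon n.
\end{equation*}
A sequence of scans with $n\to\infty$ has cutoff if and only if $t_*/n\to\infty$.
\end{corollary}

Finding $t_*$ is a problem in linear algebra. We solve it for the cyclic order and for both extremes. Let $\zeta\approx2.0888+7.4615\,i$ be a nonzero solution of $e^\zeta=1+\zeta$ with smallest real part, and let $\omega\approx4.4934$ be the smallest positive solution of $\tan\omega=\omega$.

\begin{theorem}
\label{thm:orders}
The following hold for $0<\varepsilon<1$.
\begin{enumerate}
\item The cyclic-to-random shuffle satisfies
\begin{equation*}
\tmix(\varepsilon)=\frac{n\log n}{2+2\operatorname{Re}\zeta}+O_\varepsilon(n).
\end{equation*}
\item Every scan satisfies
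\begin{equation*}
\tmix(\varepsilon)\leq\frac{n\log n}{2+\log(1+\omega^2)}+O_\varepsilon(n).
\end{equation*}
Equality holds for the back-and-forth scan $1,\ldots,n,n,\ldots,1,1,\ldots,n,\ldots$.
\item Consider the scan that alternates between the order $1,\ldots,n$ and the order that lists the positions by residue class modulo $\lceil\sqrt n\rceil$. For $\varepsilon\leq1/4$ it satisfies
\begin{equation*}
\tmix(\varepsilon)=\Theta(n\log(1/\varepsilon)),
\end{equation*}
with absolute implied constants. The same is true, with probability $1-o(1)$, of a scan whose sweep orders are drawn independently and uniformly and then fixed.
\end{enumerate}
\end{theorem}

In words, if the cards are laid out in a square and we sweep alternately by rows and by columns, then a constant number of sweeps suffices. Sweeping by rows alone takes order $\log n$ sweeps. The case of independent random orders was singled out in~\cite{MPS} as a test for their lower bound question.

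\subsection{Overview of Techniques}
The usual Fourier method for shuffles needs the eigenvalues of the walk in each irreducible representation of $S_n$. The steps of a scan do not commute, and we do not know how to diagonalize their product. We instead compare it with a tensor power.

\medskip\noindent\textbf{From One Card to the Deck.}
The density of $\sigma_t$ splits into orthogonal \emph{levels}, where level $k$ holds the information that is visible in the positions of $k$ cards but not of fewer. Let $\sA_t$ be the centered transition matrix of one card. Our main technical result, \Cref{thm:tensor}, says that on level $k$ the shuffle acts like $\sA_t^{\otimes k}$, with an error of $o(\sqrt{k/n})$ \emph{per card}. This precision is what we need, because the squared norm at level $k$ is multiplied by about $\binom nk$ in the Plancherel formula.

To prove this, we first use a cancellation on level $k$ to discard most of the moves of $k$ tagged cards. In the process that remains, a card jumps when its position is selected, and two cards interact only if one lands on the other. Inclusion-exclusion, as in Mayer's cluster expansion for gases, then separates the cards into two groups. Each card in the first group contributes a copy of $\sA_t$, with all of its cancellations intact. Each card in the second group takes part in a collision. A collision costs about $k/n$ and accounts for at most two cards, which gives $\sqrt{k/n}$ per card. The main work is to prove this when the initial and final positions are both prescribed.

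\medskip\noindent\textbf{From Scan Orders to One Card.}
Up to a scalar, $\sA_t$ is a product of orthogonal projections, the type of operator studied in~\cite{GM}. The product over one sweep approximates an explicit integral operator. Its spectral radius governs the cyclic scan, and its operator norm governs the back-and-forth scan. A sweep outputs a function that varies slowly along its own order. If the next order is well spread relative to this one, the next sweep averages that function almost to zero.

\medskip\noindent\textbf{Organization.}
\Cref{sec:related} discusses earlier work, and \Cref{sec:prelim} collects standard tools and describes the motion of one card. We prove \Cref{thm:main} and \Cref{cor:window} in \Cref{sec:deck}, and \Cref{thm:orders} in \Cref{sec:orders}. \Cref{sec:opt} discusses optimality.

\subsection{Related Work}
\label{sec:related}
The closest work is that of Mossel, Peres, and Sinclair~\cite{MPS}. They found the root $\zeta$ in the spectrum of a single card, and proved their lower bound by comparing two cards with two independent cards. They also extended Mironov's $O(n\log n)$ upper bound~\cite{mironov} to all semi-random transposition shuffles. Saloff-Coste and Z\'u\~niga~\cite{SZ} and Ganapathy~\cite{ganapathy} sharpened the upper bound to $n\log n+O(n)$ by multiplying the operator norms of the individual steps. That argument cannot distinguish between orders, and we use it only for the high levels. Pymar~\cite{pymar} used couplings to relate the mixing of $k$ cards to that of one card when $k=o(\sqrt{n/\log n})$. To reach the whole deck, we need such a comparison for $k$ nearly linear in $n$, with errors exponentially small in $k$.

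Our Fourier framework is that of Diaconis and Shahshahani~\cite{DS}. The idea of keeping the low levels explicitly in order to find a limit profile is due to Teyssier~\cite{teyssier}, who obtained a Poisson profile for random transpositions. Nestoridi~\cite{nestoridi} found the same profile for the constant sequence $\ell_t=1$. Systematic versions of other chains on permutations are analyzed in~\cite{DR,MNP,NN}.

For Gibbs samplers, general comparisons of spectral gaps were proved by Chlebicka, {\L}atuszy\'nski, and Miasojedow~\cite{CLM}, Gaitonde and Mossel~\cite{GM}, and Kwon~\cite{kwon}. Blanca and Rafid proved optimal mixing of scans for bounded-degree systems under approximate tensorization of entropy~\cite{BR1}, and cutoff for the scan of the mean-field Potts model~\cite{BR2}. In our setting all sweeps are conjugate and so have the same spectral gap. The differences in \Cref{thm:orders} come entirely from how consecutive sweeps fit together.

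\section{Preliminaries}
\label{sec:prelim}
We write $C,c$ for positive absolute constants that may change from line to line, and $m=\lfloor t/n\rfloor$ for the number of complete sweeps. We identify an operator $\mathsf M$ with its kernel via $(\mathsf Mf)(y)=\sum_xf(x)\mathsf M(x,y)$. Its operator and Hilbert--Schmidt norms are $\|\mathsf M\|_\op$ and $\|\mathsf M\|_\HS$. A function on $[n]^k$ is \emph{centered} if its sum over any one coordinate vanishes.

The distance $d(t)$ is nonincreasing. A sequence of scans has \emph{cutoff} if $\tmix(\varepsilon)/\tmix(1/4)\to1$ for every $0<\varepsilon<1$. Testing against the sign of the permutation gives
\begin{equation}
\label{eq:parity}
d(t)\geq\tfrac12\left|\E\operatorname{sgn}(\sigma_t)\right|=\tfrac12(1-2/n)^t.
\end{equation}

\subsection{Representations and Random Permutations}
For a partition $\lambda$ of $n$, let $V_\lambda$ be the corresponding irreducible orthogonal representation and $d_\lambda$ its dimension. We write $\lambda'$ for the conjugate partition and $\bar\lambda$ for $\lambda$ with its first row removed. The \emph{content} of a box is its column index minus its row index. In any representation, one step of the shuffle acts as
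\begin{equation*}
\sT_\ell=\frac1n\sum_{r=1}^n(\ell\ r).
\end{equation*}
For $\vartheta\in\{0,2\}$, we put
\begin{equation*}
\sW_t^\vartheta=(\sT_{\ell_t}-\vartheta/n)\cdots(\sT_{\ell_1}-\vartheta/n).
\end{equation*}
Thus $\sW_t^0=\E[\sigma_t]$. Since $V_{\lambda'}=V_\lambda\otimes\operatorname{sgn}$, the action of $\sW^0_t$ on $V_{\lambda'}$ is that of $(-1)^t\sW_t^2$ on $V_\lambda$. Let $\varphi$ be the density of $\sigma_t$ with respect to $\pi$. We use the following classical facts.

\begin{theorem}[\cite{diaconisbook,DS,FOW}]
\label{thm:rep}
Let $\lambda$ be a partition of $n$.
\begin{enumerate}
\item The projection of $\varphi$ onto the $\lambda$-isotypic subspace of $L^2(\pi)$ has squared norm $d_\lambda\|\sW_t^0|_{V_\lambda}\|_\HS^2$.
\item The space of functions on $k$-tuples of distinct elements of $[n]$ contains $V_\lambda$ only if $\lambda_1\geq n-k$. If $\lambda_1=n-k$, then the multiplicity is $d_{\bar\lambda}$, and $d_\lambda\leq\binom nkd_{\bar\lambda}$.
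\item On $V_\lambda$, every eigenvalue of the self-adjoint operator $n\sT_\ell-1$ is the content of a box of $\lambda$. Hence $\|\sT_\ell|_{V_\lambda}\|_\op\leq\max(\lambda_1,\lambda_1')/n$. The sum of all transpositions acts on $V_\lambda$ as the sum of the contents of $\lambda$.
\end{enumerate}
\end{theorem}

\emph{Level $k$} of $L^2(\pi)$ is the sum of the isotypic subspaces with $\lambda_1=n-k$, and $\varphi_k$ denotes the projection of $\varphi$ onto it. A function of the positions of $k$ fixed cards lies in the sum of levels $0,\ldots,k$.

We extend functions on tuples of distinct elements by zero to $[n]^k$, and write $\mathsf D$ for the orthogonal projection onto such functions. Among them, let $\mathcal H_k$ be the sum of the isotypic subspaces with $\lambda_1=n-k$, and let $\Pi_k$ be the orthogonal projection onto $\mathcal H_k$. \emph{Every function in $\mathcal H_k$ is centered.} Indeed, summing out a coordinate is an equivariant map into a representation that contains none of these $V_\lambda$. \Cref{thm:rep} also gives
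\begin{equation}
\label{eq:level}
\sum_{\lambda:\lambda_1=n-k}d_\lambda\|\sW_t^\vartheta|_{V_\lambda}\|_\HS^2\leq\binom nk\|\sW_t^\vartheta\Pi_k\|_\HS^2.
\end{equation}
Conversely, a centered function is close to $\mathcal H_k$ if it is small on tuples with a repeated entry.

\begin{lemma}
\label{lem:angle}
If $n\geq3k^2$ and $f:[n]^k\to\mathbb R$ is centered, then $\|f-\Pi_kf\|^2\leq2\|f-\mathsf Df\|^2$.
\end{lemma}
\begin{proof}
Let $g=\mathsf Df$, and write $x^{a\to r}$ for the tuple $x$ with $x_a$ replaced by $r$. On tuples of distinct elements, define $\mathsf Sg(x)=\sum_a\sum_rg(x^{a\to r})$. View $g$ as a function of $\sigma\in S_n$ through $x=(\sigma(1),\ldots,\sigma(k))$. Then $\mathsf S$ is right multiplication by $k+\sum_{a\leq k<b}(a\ b)$. The latter sum consists of all transpositions except those within $[k]$ and those within $[n]\setminus[k]$.

If $\lambda_1>n-k$, the contents of $\lambda$ sum to at least $\binom{n-k}2+n-k-k^2$. So $\mathsf S\succeq n-3k^2/2\geq n/2$ on the corresponding subspaces. As $\mathsf S$ is positive semidefinite and commutes with $\Pi_k$,
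\begin{equation*}
\frac n2\|g-\Pi_kg\|^2\leq\langle g,\mathsf Sg\rangle=\sum_a\sum_{x_{-a}\text{ distinct}}\Big(\sum_{b\neq a}f(x^{a\to x_b})\Big)^2\leq k^2\|f-g\|^2.
\end{equation*}
The equality uses that $f$ is centered. The claim follows since $f-g$ is orthogonal to $g-\Pi_kg$.
\end{proof}

We will also use Hoeffding's combinatorial central limit theorem, together with Bernstein's inequality for random permutations.

\begin{theorem}[\cite{hoeffding}; \cite{BDR}, Chapter 4]
\label{thm:clt}
Let $a$ be a nonzero real $n\times n$ matrix with zero row and column sums. Put $v=\frac1n\sum_{x,y}a(x,y)^2$ and $G=\sum_xa(x,\sigma(x))$, where $\sigma\sim\pi$. Then
\begin{equation*}
\Pr(|G|\geq u)\leq C\exp\left(-\frac{cu^2}{v+u\|a\|_\infty}\right)\quad\text{for all }u>0.
\end{equation*}
Along any sequence with $\|a\|_\infty^2/v\to0$, the variable $G/\sqrt v$ converges to a standard normal in distribution, and therefore also in all moments.
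\end{theorem}

\subsection{The Motion of One Card}
Let $\sA_t(x,y)=\Pr(\sigma_t(x)=y)-1/n$, so that $v(t)=n\|\sA_t\|_\HS^2$. Let $\sP_\ell$ be the orthogonal projection of $\mathbb R^n$ onto the centered vectors that vanish at $\ell$. On a centered vector $u$, it sets $u_\ell$ to zero and adds $u_\ell/(n-1)$ to every other entry. A direct calculation gives $\sT_\ell u=(1-1/n)\sP_\ell u$. Hence, for $t\geq1$,
\begin{equation}
\label{eq:onecard}
\sA_t=(1-1/n)^t\,\sP_{\ell_t}\cdots\sP_{\ell_1}\qquad\text{and}\qquad v(t)\leq e^{-2/n}v(t-1).
\end{equation}

Every sweep is conjugate to $\sQ_n:=\sP_n\cdots\sP_1$. For centered $u$, let $Y_i$ be the sum of the increments distributed in the first $i$ steps of this sweep. Then $Y_0=0$ and $Y_i-Y_{i-1}=(u_i+Y_{i-1})/(n-1)$, so
\begin{equation}
\label{eq:sweep}
(\sQ_nu)_i=Y_n-Y_i,\qquad Y_i=\frac1{n-1}\sum_{x\leq i}\left(\frac n{n-1}\right)^{i-x}u_x.
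\end{equation}
In particular, the entries of $\sQ_n$ are $O(1/n)$ and $\|\sQ_n\|_\HS\leq C$.

\begin{lemma}
\label{lem:flat}
If $m\geq2$, then $|\sA_t(x,y)|\leq Ce^{-m}/n$ for all $x,y$. Consequently, $v(t)\leq Cne^{-2m}$.
\end{lemma}
\begin{proof}
The rows and columns of $\sQ_n$ have norm $O(n^{-1/2})$. For $t=mn$, apply this to the first and last sweeps in \eqref{eq:onecard}, and use that the sweeps between them are contractions. Further steps are doubly stochastic and cannot increase the largest absolute entry.
\end{proof}

\section{From One Card to the Deck}
\label{sec:deck}
\subsection{Tensorization and the Distance to Uniform}
The following comparison is our main technical result.

\begin{theorem}
\label{thm:tensor}
There are absolute constants $C_0,c_0>0$ such that the following holds for every scan and for $\vartheta\in\{0,2\}$.
\begin{enumerate}
\item For every $1\leq k<n$, we have $\|\sW_{3n}^\vartheta\Pi_k\|_\HS\leq C_0^k$.
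\item Let $m\geq3$ and $1\leq k\leq c_0n/m$, and put $\eta=C_0e^{-m/10}$. Then
\begin{equation*}
\sW_t^\vartheta\Pi_k=\alpha\,\Pi_k\left(\sA_t^{\otimes k}+\mathsf E\right)\Pi_k,\qquad
\|\mathsf E\|_\HS\leq\left(\|\sA_t\|_\HS+\eta\sqrt{k/n}\right)^k-\|\sA_t\|_\HS^k,
\end{equation*}
where $\alpha=(1-(k+\vartheta)/n)^t(1-1/n)^{-kt}\in[0,e^{-\vartheta m}]$.
\end{enumerate}
\end{theorem}

We first derive the mixing results from it.

\begin{proof}[Proof of \Cref{thm:main}]
We may assume that $m$ exceeds a large absolute constant. Write $v=v(t)$ and $k_0=\lfloor c_0n/m\rfloor$, and decompose
\begin{equation*}
\varphi=1+\sum_{k=1}^{k_0}\varphi_k+\psi.
\end{equation*}
By \eqref{eq:level} and \Cref{thm:tensor}, for $1\leq k\leq k_0$,
\begin{equation}
\label{eq:bk}
\|\varphi_k\|^2\leq b_k:=\frac{(\sqrt v+\eta\sqrt k)^{2k}}{k!}\leq\left(\frac{2ev}k+2e\eta^2\right)^k.
\end{equation}

We next bound $\psi$. Taking $\vartheta=2$, the partitions with $\lambda_1'\geq n-k_0$ contribute at most $e^{-4m}(1+\sum_{k\geq1}b_k)$ to $\|\psi\|^2$. Every other partition in $\psi$ has $k:=n-\max(\lambda_1,\lambda_1')>c_0n/m$. For these, we apply the first part of \Cref{thm:tensor} to the first three sweeps, and the operator norm bound of \Cref{thm:rep} to the remaining steps. The contribution for a given $k$ is at most $2\binom nkC_0^{2k}e^{-2k(m-3)}\leq(Cme^{-2m})^k$. Thus
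\begin{equation}
\label{eq:psi}
\|\psi\|^2\leq e^{-4m}\Big(1+\sum_{k\geq1}b_k\Big)+Cme^{-2m}.
\end{equation}
Since $2d(t)\leq\|\varphi-1\|$, these bounds prove \eqref{eq:quant} when $v\leq1/20$. For larger $v$ it is trivial.

To prove \eqref{eq:profile}, it suffices to consider a sequence of instances with $m\to\infty$ and $v\to v_\infty\in[0,\infty]$, and to show that $d(t)\to2\Phi(\sqrt{v_\infty}/2)-1$. If $v_\infty=0$, this follows from \eqref{eq:quant}. Otherwise, \Cref{lem:flat} forces $n\to\infty$ and $m=O(\log n)$. Hence $k_0\to\infty$, and $\alpha\to1$ for $\vartheta=0$ and each fixed $k$. Define
\begin{equation*}
G(\sigma)=n\sum_x\sA_t(x,\sigma(x)).
\end{equation*}
By \Cref{lem:flat} and \Cref{thm:clt}, $G/\sqrt v$ is asymptotically standard normal under $\pi$, with convergence of all moments.

Suppose first that $v_\infty=\infty$. We have $\E G(\sigma_t)=v$. The function $G^2$ lies in levels $0,1,2$, and $\operatorname{Var}_\pi(G^2)=(2+o(1))v^2$. So Cauchy--Schwarz and \eqref{eq:bk} give
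\begin{equation*}
\E G(\sigma_t)^2\leq\E_\pi G^2+\sqrt{(b_1+b_2)\operatorname{Var}_\pi(G^2)}=(1+o(1))v^2.
\end{equation*}
By Chebyshev's inequality, the event $\{G>v/2\}$ has probability $1-o(1)$ under the shuffle and $o(1)$ under $\pi$. Hence $d(t)\to1$.

Now suppose that $0<v_\infty<\infty$, and let $Z\sim N(0,v_\infty)$. Let $H_k$ be the monic Hermite polynomials for $Z$, so that $\E H_k(Z)^2=k!\,v_\infty^k$ and $\sum_{k\geq0}H_k(Z)/k!=e^{Z-v_\infty/2}$ in $L^2$. We claim that for every fixed $k\geq1$,
\begin{equation}
\label{eq:hermite}
\|\varphi_k-H_k(G)/k!\|\to0.
\end{equation}
When $H_k(G)$ is expanded, only the terms involving $k$ distinct cards can correlate with $\varphi_k$. For tuples $x,y$ with distinct entries, the inner product of $\varphi_k$ with the indicator of $\{\sigma x=y\}$ is $(\sW_t^0\Pi_k)(x,y)$. Therefore, \Cref{thm:tensor} gives
\begin{equation*}
\langle\varphi_k,H_k(G)\rangle=n^k\langle\sW_t^0\Pi_k,\sA_t^{\otimes k}\rangle_\HS=n^k\|\Pi_k\sA_t^{\otimes k}\Pi_k\|_\HS^2+o(1).
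\end{equation*}
Each row or column of $\sA_t$ has squared norm at most $Ce^{-2m}/n$. So the rows, or the columns, of $\sA_t^{\otimes k}$ indexed by tuples with a repeated entry have total squared norm at most $Ck^2e^{-2m}v^{k-1}n^{-k}=o(n^{-k})$. All rows and columns are centered, so \Cref{lem:angle} lets us remove both copies of $\Pi_k$ at a cost of $o(1)$. Thus $\langle\varphi_k,H_k(G)\rangle\to v_\infty^k$. Since also $\limsup\|\varphi_k\|^2\leq v_\infty^k/k!$ and $\|H_k(G)\|^2\to k!\,v_\infty^k$, expanding the square proves \eqref{eq:hermite}.

Finally, $\|\psi\|\to0$ by \eqref{eq:psi}, and eventually $b_k\leq2^{-k}$ for all $k\geq20v_\infty$. We may therefore truncate at a fixed level, pass to the limit, and then remove the truncation. This yields
\begin{equation*}
d(t)=\tfrac12\E_\pi|\varphi-1|\to\tfrac12\E\left|e^{Z-v_\infty/2}-1\right|=2\Phi(\sqrt{v_\infty}/2)-1.\qedhere
\end{equation*}
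\end{proof}

\begin{proof}[Proof of \Cref{cor:window}]
Let $b$ be a sufficiently large integer depending on $\varepsilon$. By \eqref{eq:onecard}, $v(t_*+bn)\leq e^{-2b}$, so $d(t_*+bn)\leq\varepsilon$. If $t_*>2bn$, then $t=t_*-1-bn$ satisfies $t\geq bn$ and $v(t)\geq e^{2b}$, so $d(t)>\varepsilon$ by \eqref{eq:profile}. If $t_*\leq2bn$, the required lower bound is trivial. This proves the first claim, and hence cutoff when $t_*/n\to\infty$.

If instead $t_*=O(n)$ along a subsequence, then $\tmix(1/4)=O(n)$ there. But \eqref{eq:parity} gives $\tmix(\varepsilon)\geq cn\log(1/\varepsilon)$ for small $\varepsilon$, which rules out cutoff.
\end{proof}

\subsection{Expansion into Histories}
We now reduce \Cref{thm:tensor} to a counting problem. The objects to be counted describe tagged cards, of which only a subset $U$ interact.

\begin{definition}
Let $S$ be a finite set of cards and let $U\subseteq S$. Consider a sequence $z_0,\ldots,z_t\in[n]^S$, where $z_0$ has distinct entries. We say that card $a$ \textbf{jumps} to $z_s(a)$ at step $s$ if $z_{s-1}(a)=\ell_s$. The jump is a \textbf{loop} if $z_s(a)=\ell_s$. The sequence is a \textbf{$U$-history} if:
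\begin{enumerate}
\item Only cards of $U$ make loops.
\item If card $b$ does not jump at step $s$, then $z_s(b)=z_{s-1}(b)$, unless $b\in U$ and a card of $U$ jumps to $z_{s-1}(b)$ at this step. In that case $z_s(b)=\ell_s$. We then say that $b$ is \textbf{displaced}, and call the jump an \textbf{exchange}.
\end{enumerate}
A jump at step $s$ is a \textbf{contact} if its destination is occupied at time $s-1$. The contact \textbf{involves} the jumping card and all cards at that destination. A card is \textbf{isolated} if it is involved in no contact.
\end{definition}

Loops and exchanges are contacts. The cards of $U$ always occupy distinct positions, while the other cards move without regard to any other card. We define the \emph{mass} of a history with $N$ jumps, $N_0$ of which are loops, to be $(1.1/n)^N2^{N_0}$. Put $\Lambda=2.43$, and note that $\log\Lambda<0.89$.

\begin{lemma}
\label{lem:count}
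Let $|S|=j\geq1$, $U\subseteq S$, and $m\geq3$. Suppose that $x,y\in[n]^S$ each have distinct entries.
\begin{enumerate}
\item If $t=3n$, the total mass of the $U$-histories from $x$ to $y$ is at most $(C/n)^j$.
\item If $j\leq cn/m$, their total mass is at most $(C\Lambda^m/n)^j$. The total mass of those with no isolated card is at most $(C\Lambda^m/n)^j(mj/n)^{j/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of \Cref{thm:tensor}]
Let $f\in\mathcal H_k$, and let $y$ have distinct entries. Write $y^{ab}$ for $y$ with entries $a$ and $b$ interchanged. Then
\begin{equation}
\label{eq:cancel}
(n\sT_\ell-\vartheta)f(y)=\begin{cases}(n-k-\vartheta)f(y)+\sum_af(y^{a\to\ell})&\text{if $\ell$ does not occur in $y$},\\
-\vartheta f(y)+\sum_{b\neq a}f(y^{ab})&\text{if }y_a=\ell.\end{cases}
\end{equation}
In the second case we have dropped $\sum_rf(y^{a\to r})$, which vanishes because $f$ is centered. The four terms in \eqref{eq:cancel} correspond to the four possible steps of a $[k]$-history: no jump, a jump to an empty position, a loop, and an exchange.

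Since $\sT_\ell$ preserves $\mathcal H_k$, we can iterate \eqref{eq:cancel}. On $\mathcal H_k$, the operator $\sW_t^\vartheta$ therefore agrees with a kernel whose $(x,y)$ entry is a sum over $[k]$-histories from $x$ to $y$. A step with no jump has weight $(n-k-\vartheta)/n$, a loop has weight $-\vartheta/n$, and any other jump has weight $1/n$. In absolute value, the weight of a history is at most its mass. For $t=3n$, this kernel has at most $n^{2k}$ nonzero entries, each bounded by $(C/n)^k$ by \Cref{lem:count}. This proves the first part.

For the second part, put $\beta=1/(n-k-\vartheta)$. We take $c_0$ small enough that $\beta\leq1.05/n$ and that \Cref{lem:count} applies to all $j\leq k$. For $U\subseteq S\subseteq[k]$, let $\mathsf H_{S,U}(x,y)$ be the sum of $\beta^N(-\vartheta)^{N_0}$ over the $U$-histories of the cards $S$ from $x$ to $y$. Then $\sW_t^\vartheta$ agrees on $\mathcal H_k$ with $\alpha\theta^k\mathsf H_{[k],[k]}$, where $\theta=(1-1/n)^t\leq e^{-m}$.

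Let $\sB_\beta$ be the kernel $\mathsf H_{S,\emptyset}$ for a single card. The cards outside $U$ contribute independent factors of $\sB_\beta$. So by inclusion-exclusion, between tuples with distinct entries,
\begin{equation}
\label{eq:mayer}
\mathsf H_{[k],[k]}=\sum_{S\subseteq[k]}\mathsf J_S\otimes\sB_\beta^{\otimes([k]\setminus S)},\qquad\mathsf J_S:=\sum_{U\subseteq S}(-1)^{|S\setminus U|}\mathsf H_{S,U}.
\end{equation}
Here $\mathsf J_\emptyset=1$, and we set $\mathsf J_S(x,y)=0$ if $x$ or $y$ has a repeated entry.

Suppose card $a$ is isolated in a sequence $z$. Then it makes no loop, it lands on no card, and no card lands on it. So $z$ is a $(U\cup\{a\})$-history if and only if it is a $(U\setminus\{a\})$-history, and its weight is the same in both. Such sequences cancel in $\mathsf J_S$. For $|S|=j\geq1$, \Cref{lem:count} now gives
\begin{equation}
\label{eq:J}
\|\theta^j\mathsf J_S\|_\HS\leq\left(Ce^{-m}\Lambda^m\sqrt{mj/n}\right)^j\leq\left(\tfrac12\eta\sqrt{k/n}\right)^j,
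\end{equation}
provided $C_0$ is large enough.

It remains to compare $\sB_\beta$ with $\sA_t$. Let $\mathsf C$ be the orthogonal projection onto centered vectors, and let $\beta_0=1/(n-1)$. The case $k=1$, $\vartheta=0$ above shows that $\sA_t=\theta\,\mathsf C\sB_{\beta_0}\mathsf C$. Moreover,
\begin{equation*}
0\leq\beta^N-\beta_0^N\leq N(1-\beta_0/\beta)\beta^N\leq C(k/n)(1.1/n)^N.
\end{equation*}
Applying \Cref{lem:count} with $j=1$, we find that
\begin{equation}
\label{eq:B}
\|\theta\,\mathsf C\sB_\beta\mathsf C-\sA_t\|_\HS\leq Ce^{-m}\Lambda^mk/n\leq\tfrac12\eta\sqrt{k/n}.
\end{equation}

Now multiply \eqref{eq:mayer} by $\theta^k$, and by $\Pi_k$ on both sides. Functions in $\mathcal H_k$ are centered, so each $\sB_\beta$ may be replaced by $\mathsf C\sB_\beta\mathsf C$. Write each factor $\theta\,\mathsf C\sB_\beta\mathsf C$ as $\sA_t$ plus an error, and expand. One term is $\sA_t^{\otimes k}$; let $\mathsf E$ be the sum of the others. Hilbert--Schmidt norms multiply under tensor products, so \eqref{eq:J}, \eqref{eq:B}, and the binomial theorem give the stated bound on $\mathsf E$.
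\end{proof}

\subsection{Counting Histories}
Each prescribed final position should cost a factor $1/n$, and so should each contact. The exception is a final position that stays occupied from start to finish, since no card needs to jump there afresh. We will show that each such position instead removes one degree of freedom from the pattern of contacts.

\begin{proof}[Proof of \Cref{lem:count}]
Fix $S,U,x,y$. All histories below are $U$-histories from $x$ to $y$, and all arbitrary choices are made by a fixed rule.

\medskip\noindent\textbf{Skeletons.}
A \emph{move} of a card is a jump or a displacement. The $n_a$ moves of card $a$ divide its trajectory into $n_a+1$ \emph{stays}, which we name by the card and their order of occurrence. The first is \emph{initial} and the last is \emph{final}. For a stay $u$, let $u^-$ and $u^+$ be the previous and next stays of the same card. Let $q=\sum_a(n_a+1)$ be the total number of stays. Note that every card moves at least once in every complete sweep.

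We \emph{record} all loops, all exchanges, and an earliest contact involving each non-isolated card. Let $h$ be the number of recorded contacts. After a loop or an exchange at step $s$, position $\ell_s$ is occupied by a card of $U$ for the rest of the sweep. So there are at most $j$ of these per sweep, and
\begin{equation}
\label{eq:hmax}
h\leq(m+2)j.
\end{equation}

We encode a recorded contact as a pair of stays $(w,u)$. Here $u$ is the stay begun by the jump, and $w$ is a stay in progress at the destination just before the jump. For a loop we take $w=u^-$, and for an exchange we take the stay of the displaced card. The exchanges are then exactly the pairs whose cards are distinct members of $U$. The \emph{skeleton} of the history consists of the numbers $(n_a)$ and the set of these $h$ pairs.

By induction on time, a card is alone at its position until it is first involved in a contact. Therefore, every non-isolated card appears in a recorded pair.

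The skeleton defines a directed graph on stays. Each pair $(w,u)$ gives a \emph{jump edge} $w\to u$. An exchange also gives a \emph{displacement edge} $u^-\to w^+$. The two ends of an edge have the same position, and the tail is in progress just before the head begins. Every stay has at most one incoming edge. So the graph is a forest, and each tree has a single position. If the history has $N$ jumps, the roots are the $j$ initial stays and the $N-h$ stays begun by unrecorded jumps.

Since $y$ has distinct entries, a tree contains at most one final stay. Call a tree \emph{persistent} if it contains both an initial and a final stay, and \emph{free} if it contains neither. Let $g\leq j$ and $F$ be the numbers of persistent and free trees. Define the \emph{excess} of the skeleton to be $r=h-g$. Counting trees gives $j+N-h=F+2j-g$, that is,
\begin{equation}
\label{eq:trees}
N=F+j+r.
\end{equation}

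\medskip\noindent\textbf{Bounding the Excess.}
The \emph{spine} of a persistent tree is the path from its initial stay to its final stay. Suppose step $s$ selects the position of this tree. Let $w$ be the last stay on the spine that begins before step $s$. Then $w$ is in progress at time $s-1$, and so it ends with a jump at step $s$. The next stay on the spine must therefore begin at step $s$, at position $\ell_s$. This requires a loop or an exchange at step $s$ with an edge on the spine. Since $m\geq3$, each spine obtains at least three recorded contacts in this way. Different spines obtain different contacts, because their positions differ. In particular, $r\geq0$.

We claim that
\begin{equation}
\label{eq:excess}
r\geq j/2\quad\text{if no card is isolated.}
\end{equation}
View the recorded pairs as edges of a multigraph on the cards, and note that each tree lies within one component. Consider a component with $j'$ cards, $h'$ pairs, and $g'$ persistent trees. Then $h'\geq\max(1,j'-1,3g')$. If $g'=0$, this gives $h'\geq j'/2$. Otherwise $h'\geq3$, and $h'-g'\geq2h'/3\geq(h'+1)/2\geq j'/2$. Summing over components proves \eqref{eq:excess}.

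\medskip\noindent\textbf{Histories with a Given Skeleton.}
Fix a skeleton, and choose a leaf in each free tree. A stay that ends in a displacement has a child, so each chosen leaf ends in a jump. The time $s$ of this jump reveals the position $\ell_s$ of its tree. The positions of the other trees are given by $x$ and $y$, and the positions of all the stays determine the history. It thus suffices to count, for each card $a$, the possible sets $I_a\subseteq[t]$ of times at which its chosen leaves end.

The size $f_a$ of $I_a$ is fixed by the skeleton, and $\sum_af_a=F$. Let $\operatorname{miss}(I)$ be the number of complete sweeps disjoint from $I$. Since card $a$ moves in every complete sweep, $\operatorname{miss}(I_a)\leq n_a-f_a$. Factoring over sweeps,
\begin{equation*}
\sum_{I\subseteq[t]}(1.2/n)^{|I|}\,10^{-\operatorname{miss}(I)}\leq e^{1.2}\left(e^{1.2}-0.9\right)^m\leq4\Lambda^m.
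\end{equation*}
Hence there are at most $4\Lambda^m(n/1.2)^{f_a}10^{n_a-f_a}$ choices of $I_a$.

By \eqref{eq:trees}, we have $\sum_an_a\leq N+h\leq F+2j+2r$. Each history has mass at most $(1.1/n)^{F+j+r}2^{j+r}$. So the total mass of the histories with this skeleton is at most
\begin{equation}
\label{eq:perskeleton}
\left(\frac{C\Lambda^m}n\right)^j\left(\frac Cn\right)^r\left(\frac{11}{12}\right)^q,
\end{equation}
where we used $q\leq F+3j+2r$ to replace the exponent $F$ by $q$.

\medskip\noindent\textbf{The Number of Skeletons.}
We claim that for given $(n_a)$, $g$, and $r$, the number of skeletons of histories is at most
\begin{equation}
\label{eq:skeletons}
\binom{q^2}r\binom{5q}{2g}.
\end{equation}
To show this, we delete $g$ of the $h$ pairs. We then recover them from the other $r$ pairs together with five sets of stays of total size $2g$.

Form a multigraph $\Gamma$ whose vertices are the spines and an extra vertex $\infty$. A recorded contact with edges on two spines joins those spines. They are distinct, since the two edges of an exchange have different positions. A recorded contact with exactly one edge on a spine joins that spine to $\infty$. Let $\mathcal D_1$ be the set of contacts in a spanning forest of $\Gamma$. Root the component of $\infty$ at $\infty$, and root the other components arbitrarily.

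Consider a component $\mathcal C$ of $\Gamma$ that has $p$ spines and does not contain $\infty$. Every edge on these spines comes from an exchange $(w,u)$ for which all four stays $w,w^+,u^-,u$ lie on spines of $\mathcal C$. So the set of stays on these spines is closed under passing to the previous or next stay of the same card. It therefore consists of all the stays of exactly $p$ cards, and every move of these cards belongs to an exchange in $\mathcal C$.

There are at least $3p$ exchanges in $\mathcal C$, and only $p-1$ of them lie in $\mathcal D_1$. The others, viewed as edges on these $p$ cards, must contain a cycle. Choose one exchange on such a cycle. Let $\mathcal D_2$ be the set of chosen exchanges, one for each such component. Then $|\mathcal D_1|+|\mathcal D_2|=g$, and these are the pairs we delete.

For $\mathcal D_2$, we keep two sets: the first members of its pairs and the second members. The two cards of a pair in $\mathcal D_2$ are still connected by undeleted exchanges. Cards from different pairs are not. This recovers $\mathcal D_2$.

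Each contact in $\mathcal D_1$ joins a spine to its parent in the rooted forest. We \emph{mark} the edge of the contact that lies on the child spine, so every persistent tree has at most one marked edge. We keep three sets: the tails of the marked jump edges, the tails of the marked displacement edges, and the heads of all marked edges.

Suppose the edges known so far connect a marked tail to the initial stay of $a$, and a marked head to the final stay of $b$, where $x_a=y_b$. Then this tail and head lie in the same persistent tree, and so they form its marked edge. The edge and its type determine the contact. This rule always applies to a deepest spine whose marked edge is still missing, since all its other edges are known. Repeating it recovers $\mathcal D_1$ and proves \eqref{eq:skeletons}.

\medskip\noindent\textbf{Summation.}
Using $q^i/i!\leq50^ie^{q/50}$ with $i=2r$ and $i=2g$, the quantity \eqref{eq:skeletons} is at most $C^j(Cr)^re^{q/25}$, where $0^0=1$. Since $e^{1/25}\cdot11/12<0.96$, we may multiply by \eqref{eq:perskeleton} and sum over $(n_a)$ and $g$ at the cost of a further factor $C^j$. The total mass of the histories of excess $r$ is thus at most
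\begin{equation*}
\left(\frac{C\Lambda^m}n\right)^j\left(\frac{Cr}n\right)^r.
\end{equation*}
If $t=3n$, then $r\leq5j\leq5n$ by \eqref{eq:hmax}, and summing over $r$ gives the first part of the lemma. In general, \eqref{eq:hmax} bounds the last factor by $(Cmj/n)^r$. When $j\leq cn/m$, this is a geometric sequence with ratio at most $1/2$. Summing over $r\geq0$, or over $r\geq j/2$ as allowed by \eqref{eq:excess}, gives the second part.
\end{proof}

\section{From Scan Orders to One Card}
\label{sec:orders}
We now prove \Cref{thm:orders} by estimating $v(t)$. The continuous analogue of \eqref{eq:sweep} is the Hilbert--Schmidt operator on $L^2[0,1]$ given by
\begin{equation*}
u\mapsto Y(1)-Y(\cdot),\qquad Y(s)=\int_0^se^{s-x}u(x)\,dx.
\end{equation*}
Here $Y'-Y=u$ and $Y(0)=0$, so the operator preserves integrals. Let $\sQ$ be its restriction to the functions of mean zero.

Identify $\mathbb R^n$ with the step functions on $n$ equal intervals, and extend $\sQ_n$ by zero on their orthogonal complement. The integral kernel given by \eqref{eq:sweep} differs from $e^{1-x}-\mathbf 1_{\{x\leq s\}}e^{s-x}$ by $O(1)$ on the $n$ diagonal cells and by $O(1/n)$ elsewhere. Therefore,
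\begin{equation}
\label{eq:limit}
\|\sQ_n-\sQ\|_\HS=O(n^{-1/2}).
\end{equation}
In particular, $\sQ$ is a contraction.

\begin{lemma}
\label{lem:spectrum}
We have $\|\sQ^m\|_\HS=\Theta(e^{-m\operatorname{Re}\zeta})$ for $m\geq1$, and $\|\sQ\|_\op=(1+\omega^2)^{-1/2}$.
\end{lemma}

For two orders of $[n]$, let $I_a$ and $I_a'$ be their respective sets of first $a$ positions. Their \emph{discrepancy} is $\max_{a,b}\big||I_a\cap I_b'|-ab/n\big|$.

\begin{lemma}
\label{lem:disc}
If two consecutive sweeps have discrepancy $\Delta$, then the product of their $2n$ projections $\sP_\ell$ has operator norm at most $C\Delta/n$.
\end{lemma}

\begin{proof}[Proof of \Cref{thm:orders}]
For the cyclic scan, \eqref{eq:limit} and telescoping give $\|\sQ_n^m-\sQ^m\|_\HS=O(m/\sqrt n)$. So for $1\leq m\leq\log n$, \eqref{eq:onecard} and \Cref{lem:spectrum} yield
\begin{equation*}
\sqrt{v(mn)}=\Theta\left(\sqrt n\,e^{-m(1+\operatorname{Re}\zeta)}\right)+O(me^{-m}).
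\end{equation*}
Hence $t_*=n\log n/(2+2\operatorname{Re}\zeta)+O(n)$, and the first part follows from \Cref{cor:window}.

For any scan, the product of the projections over $m$ sweeps has Hilbert--Schmidt norm at most $\|\sQ_n\|_\HS\|\sQ_n\|_\op^{m-1}$. For the back-and-forth scan, the product alternates between $\sQ_n$ and $\sQ_n^*$, so its operator norm is exactly $\|\sQ_n\|_\op^m$. By \eqref{eq:limit} and \Cref{lem:spectrum}, for large $n$ and $1\leq m\leq\log n$ every scan satisfies
\begin{equation*}
v(mn)\leq Cn\,e^{-2m}(1+\omega^2)^{-m},
\end{equation*}
and the back-and-forth scan attains this up to a constant. The second part follows from \Cref{cor:window}.

For the third part, let $p=\lceil\sqrt n\rceil$. An initial segment of the second order is a union of at most $p$ residue classes and part of one more. Each full class contributes at most $2$ to the discrepancy, and the partial class at most $p$. So $\Delta\leq3p$. For two independent uniform orders, Hoeffding's inequality for sampling without replacement and a union bound give $\Delta\leq n^{3/4}$ with probability $1-o(1)$.

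In either case, apply \Cref{lem:disc} to the first two pairs of sweeps, and use $\|\sQ_n\|_\HS\leq C$ for the fifth sweep. This gives $v(5n)\leq C$. By \eqref{eq:onecard} and \eqref{eq:quant}, it follows that $d(t)\leq Ce^{-t/(10n)}$. The matching lower bound on the mixing time comes from \eqref{eq:parity}.
\end{proof}

It remains to prove the two lemmas.

\begin{proof}[Proof of \Cref{lem:spectrum}]
We first compute the resolvent on all of complex $L^2[0,1]$. Write $\mu\neq0$ as $1/(1+z)$. The equation $Y(1)-Y-\mu u=g$ is equivalent to
\begin{equation*}
Y(s)=(1+z)\int_0^se^{-z(s-x)}\big(Y(1)-g(x)\big)\,dx.
\end{equation*}
Setting $s=1$ gives a linear equation for $Y(1)$ with coefficient $-e^{-z}(e^z-1-z)/z$. This entire function vanishes exactly at the solutions of $e^z=1+z$, and all its zeros are simple. So the nonzero eigenvalues are the corresponding numbers $\mu=e^{-z}$, and they are simple poles of the resolvent.

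For $z=0$, the eigenfunctions are the multiples of $1-s$, which does not have mean zero. All other eigenfunctions have mean zero, as integrals are preserved. Thus the compact operator $\sQ$ has spectral radius $e^{-\operatorname{Re}\zeta}$, and its nonzero eigenvalues are semisimple. It follows that $\|\sQ^m\|_\op=\Theta(e^{-m\operatorname{Re}\zeta})$. The first claim holds because $\|\sQ^m\|_\op\leq\|\sQ^m\|_\HS\leq\|\sQ\|_\HS\|\sQ^{m-1}\|_\op$.

For the second claim, let $\mathsf Ru(s)=u(1-s)$. We have $\sQ_n^*=\mathsf R\sQ_n\mathsf R$, so $\mathsf R\sQ$ is self-adjoint by \eqref{eq:limit}. Its eigenvalue equation is
\begin{equation*}
Y(1)-Y(1-s)=\mu\big(Y'(s)-Y(s)\big).
\end{equation*}
For $\mu\neq0$ the solutions are smooth. In terms of $\rho=Y'$, the equation is equivalent to
\begin{equation}
\label{eq:rho}
\rho(0)=0,\qquad\rho(1-s)=\mu\big(\rho'(s)-\rho(s)\big).
\end{equation}
Differentiating, and using \eqref{eq:rho} at both $s$ and $1-s$, gives $\rho''=(1-\mu^{-2})\rho$.

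If $|\mu|=1$, then $\rho$ is a multiple of $s$ and $u$ is a multiple of $s-s^2/2$, which does not have mean zero. So $|\mu|<1$, and $\rho$ is a multiple of $\sin(\xi s)$, where $\xi>0$ and $\mu^{-2}=1+\xi^2$. This function solves \eqref{eq:rho} exactly when $\mu=\cos\xi$ and $\tan\xi=\xi$. The resulting eigenfunction has mean zero since $\mu\neq1$. The largest value of $|\mu|$ corresponds to $\xi=\omega$.
\end{proof}

\begin{proof}[Proof of \Cref{lem:disc}]
We use summation by parts, as in Koksma's inequality. Relabel the positions so that the first order is $1,\ldots,n$. Let $u$ be a centered unit vector and let $w=\sQ_nu$. By \eqref{eq:sweep}, and because $w$ is centered,
\begin{equation*}
w=\sum_{a=1}^{n-1}(Y_{a+1}-Y_a)\left(\mathbf 1_{I_a}-a/n\right),\qquad\sum_{a=1}^{n-1}|Y_{a+1}-Y_a|\leq\frac Cn\|u\|_1\leq\frac C{\sqrt n}.
\end{equation*}
So the sum of $w$ over any $I_b'$ is at most $C\Delta/\sqrt n$ in absolute value. Now apply \eqref{eq:sweep} to $w$ in the second order. The coefficients there are monotone and $O(1/n)$, so summation by parts bounds every entry of the output by $C\Delta n^{-3/2}$. Its norm is thus at most $C\Delta/n$.
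\end{proof}

\section{Optimality of Results}
\label{sec:opt}
\noindent\textbf{The Range of Mixing Times.}
By \eqref{eq:parity}, no semi-random transposition shuffle has $\tmix(1/4)=o(n)$. So \Cref{thm:orders} identifies both extremes among scans. Every intermediate constant $0<a<1/(2+\log(1+\omega^2))$ also occurs. Perform $\lfloor a\log n\rfloor$ back-and-forth sweeps, and then switch to the alternating scan of \Cref{thm:orders}. The estimates above show that $v(t)\to\infty$ at the time of the switch and that $v(t)=O(1)$ five sweeps later. This scan therefore has cutoff at $an\log n$.

\medskip\noindent\textbf{Necessity of the Error Term.}
The error in \Cref{thm:main} cannot tend to zero with $n$ when the number of sweeps is fixed. For the alternating scan, \Cref{lem:disc} gives $v(mn)\to0$ for each fixed $m\geq5$. But \eqref{eq:parity} shows that $d(mn)\geq\frac12e^{-2m}-o(1)$.

\medskip\noindent\textbf{Sequences Other Than Scans.}
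The Gaussian formula does not hold for arbitrary sequences $(\ell_t)$. For the constant sequence, mixing is governed by untouched cards and the limit profile is Poisson~\cite{nestoridi}. It would be interesting to find one formula that accounts for both untouched cards and single-card bias, and so covers every semi-random transposition shuffle.

\begin{thebibliography}{HDMR16}
\bibitem[AD86]{AD} D. Aldous and P. Diaconis. Shuffling cards and stopping times. \emph{Amer. Math. Monthly}, 93, 1986.
\bibitem[BDR15]{BDR} B. Bercu, B. Delyon, and E. Rio. \emph{Concentration Inequalities for Sums and Martingales}. Springer, 2015.
\bibitem[BR26a]{BR2} A. Blanca and M. T. Rafid. Mixing and cutoff for the systematic scan dynamics of the mean-field ferromagnetic Potts model. arXiv:2607.09841, 2026.
\bibitem[BR26b]{BR1} A. Blanca and M. T. Rafid. Optimal mixing of the systematic scan dynamics via approximate tensorization of entropy. arXiv:2609.05750, 2026.
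\bibitem[CLM25]{CLM} I. Chlebicka, K. {\L}atuszy\'nski, and B. Miasojedow. Solidarity of Gibbs samplers: the spectral gap. \emph{Ann. Appl. Probab.}, 35, 2025.
\bibitem[Dia88]{diaconisbook} P. Diaconis. \emph{Group Representations in Probability and Statistics}. Institute of Mathematical Statistics, 1988.
\bibitem[Dia13]{diaconis} P. Diaconis. Some things we've learned (about Markov chain Monte Carlo). \emph{Bernoulli}, 19, 2013.
\bibitem[DR00]{DR} P. Diaconis and A. Ram. Analysis of systematic scan Metropolis algorithms using Iwahori--Hecke algebra techniques. \emph{Michigan Math. J.}, 48, 2000.
\bibitem[DS81]{DS} P. Diaconis and M. Shahshahani. Generating a random permutation with random transpositions. \emph{Z. Wahrsch. Verw. Gebiete}, 57, 1981.
\bibitem[FOW85]{FOW} L. Flatto, A. M. Odlyzko, and D. B. Wales. Random shuffles and group representations. \emph{Ann. Probab.}, 13, 1985.
\bibitem[Gan07]{ganapathy} M. Ganapathy. Robust mixing. \emph{Electron. J. Probab.}, 12, 2007.
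\bibitem[GM24]{GM} J. Gaitonde and E. Mossel. Comparison theorems for the mixing times of systematic and random scan dynamics. arXiv:2410.11136, 2024.
\bibitem[HDMR16]{He} B. He, C. De Sa, I. Mitliagkas, and C. R\'e. Scan order in Gibbs sampling: models in which it matters and bounds on how much. In \emph{NeurIPS}, 2016.
\bibitem[Hoe51]{hoeffding} W. Hoeffding. A combinatorial central limit theorem. \emph{Ann. Math. Statist.}, 22, 1951.
\bibitem[Kwo26]{kwon} Y. Kwon. Cost comparisons for random and deterministic scans in component-wise Markov chains. arXiv:2610.01121, 2026.
\bibitem[LP17]{LP} D. A. Levin and Y. Peres. \emph{Markov Chains and Mixing Times}. American Mathematical Society, second edition, 2017.
\bibitem[Mir02]{mironov} I. Mironov. (Not so) random shuffles of RC4. In \emph{CRYPTO}, 2002.
\bibitem[MNP14]{MNP} B. Morris, W. Ning, and Y. Peres. Mixing time of the card-cyclic-to-random shuffle. \emph{Ann. Appl. Probab.}, 24, 2014.
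\bibitem[MPS04]{MPS} E. Mossel, Y. Peres, and A. Sinclair. Shuffling by semi-random transpositions. In \emph{FOCS}, 2004.
\bibitem[Nes24]{nestoridi} E. Nestoridi. Comparing limit profiles of reversible Markov chains. \emph{Electron. J. Probab.}, 29, 2024.
\bibitem[NN19]{NN} D. Nam and E. Nestoridi. Cutoff for the cyclic adjacent transposition shuffle. \emph{Ann. Appl. Probab.}, 29, 2019.
\bibitem[Pym13]{pymar} R. Pymar. Partial mixing of semi-random transposition shuffles. Preprint, 2013.
\bibitem[RR15]{RR} G. O. Roberts and J. S. Rosenthal. Surprising convergence properties of some simple Gibbs samplers under various scans. \emph{Int. J. Statist. Probab.}, 2015.
\bibitem[SZ07]{SZ} L. Saloff-Coste and J. Z\'u\~niga. Convergence of some time inhomogeneous Markov chains via spectral techniques. \emph{Stochastic Process. Appl.}, 117, 2007.
\bibitem[Tey20]{teyssier} L. Teyssier. Limit profile for random transpositions. \emph{Ann. Probab.}, 48, 2020.
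\end{thebibliography}
\end{document}
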